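\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=3cm]{geometry}

\newcommand{\define}[1]{{\bf\boldmath #1}}
\newcommand{\maps}{\colon}
\newcommand{\B}{\mathcal B}
\newcommand{\F}{\mathcal F}
\newcommand{\PP}{\mathcal P}
\newcommand{\T}{\mathcal T}
\newcommand{\U}{\mathcal U}
\newcommand{\Z}{\mathcal Z}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\Cat}{\mathsf{Cat}}
\newcommand{\Vect}{\mathsf{Vect}}
\newcommand{\Pres}{\mathsf{Pr}}
\newcommand{\Bimod}{\mathsf{Bimod}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Lin}{\mathrm{Lin}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\gen}[1]{\langle #1\rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title{The Cobordism Hypothesis for the Circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

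\begin{document}

\begin{abstract}
We study $n$-dimensional TQFTs that are extended down to closed 1-manifolds, with values in an arbitrary presentable higher category. For every $n \ge 3$ we prove that an oriented theory of this sort with no nontrivial local operators extends canonically to points as a projective theory, and that its value on the circle is a nondegenerate braided algebra. Using the cobordism hypothesis, we then classify these theories: they are the same as simple modular algebras with a trivialization of their anomaly. For complex braided monoidal 2-categories and 4-dimensional TQFTs, the case raised by Baez and Neuchl, the anomaly is a single sign. We also determine which of these theories come from the center construction.
\end{abstract}

\maketitle

\section{Introduction}

An $n$-dimensional topological quantum field theory (TQFT) is `extended to circles' if it assigns data to closed 1-manifolds, to cobordisms between these, and so on up to dimension $n$, but not necessarily to points. In the linear case its value on the circle is a braided monoidal $(n-2)$-category. For $n = 4$ this structure was described by Crane and Yetter \cite{CY}, and it was a principal motive for the work of Baez and Neuchl \cite{BN} on braided monoidal 2-categories. They hoped to go in the other direction: to find conditions under which a braided monoidal 2-category gives a 4-dimensional TQFT, with their center construction supplying examples. Here we find such conditions, necessary and sufficient among theories with no nontrivial local operators, and we do so in all dimensions at once.

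In dimension 3 the answer is well known. Reshetikhin and Turaev \cite{RT,Turaev} built TQFTs from modular tensor categories. Bartlett, Douglas, Schommer-Pries and Vicary \cite{BDSV} proved a converse, and Lim \cite{Lim} has compared the two constructions. In dimension 2, Brochier and Woike \cite{BW} have classified modular functors with values in a bicategory. The converse in dimension 3 rests on a presentation of the cobordism bicategory, and we know of no such presentation in higher dimensions.

For theories defined all the way down to points there is of course a classification in every dimension, namely the cobordism hypothesis \cite{BD,Lurie}. But a theory extended to circles comes with no value on the point. Often there is none to be found in the expected place: a modular tensor category need not be the center of any fusion category. Our approach will be to manufacture the missing value out of the theory itself.

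\subsection{Extending to Points}

Call an oriented theory $\F$ `simple' if the $n$-disc gives an isomorphism $1 \to \F(S^{n-1})$. For a linear theory this says that the space of local operators is one-dimensional. Our first goal is to show that for $n \ge 3$,
\begin{quote}
\emph{every simple TQFT extended to circles extends canonically to points as a projective TQFT, and its value on the circle is nondegenerate.}
\end{quote}
This is the content of Theorems \ref{simple} and \ref{extension}, whose proofs do not use the cobordism hypothesis. The target may be any presentable higher category, so it may be linear, super or derived, and no semisimplicity is assumed.

The idea is as follows. We linearize the fully extended cobordism category and replace each closed 1-manifold by its value under $\F$. This is a higher version of the universal construction of Blanchet, Habegger, Masbaum and Vogel \cite{BHMV}. It provides a value on the point, but in a category that might be much too big to be useful. The crux is to show that a \emph{pair} of oppositely oriented points gives nothing new. Such a pair bounds an arc. Taking counits of adjunctions repeatedly, we pass from this arc to a saddle and eventually to an $n$-dimensional handle. In a simple theory the handle gives a split epimorphism, since joining two $n$-discs by a tube has an invertible effect. A descent lemma carries this fact back down, one dimension at a time, to the pair of points.

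Splittings of this kind are the theme of Gaiotto and Johnson-Freyd's theory of condensation \cite{GJF}. That a theory without local operators should be governed by a nondegenerate braided higher category is a principle from the study of topological order, due to Kong and Wen \cite{KW} and developed by Johnson-Freyd \cite{JF} in a setting where full locality and semisimplicity are built in.

\subsection{Modular Algebras and Centers}

Our second goal is the classification. We define nondegeneracy for a braided algebra by four algebraic conditions, closely related to the invertibility criterion of Brochier, Jordan, Safronov and Snyder \cite{BJSS}. A `modular algebra' is a nondegenerate one with the structure of a homotopy $\SO(n)$-fixed point, which plays the part of a ribbon structure. It has an `anomaly', a map of spectra
\[ \tau_{\ge 1} \Sigma^n MT\SO(n) \to W, \]
where $W$ is a spectrum whose $\pi_0$ is a higher Witt group. Theorem \ref{classification} says that
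\begin{quote}
\emph{simple TQFTs extended to circles are the same as simple modular algebras equipped with a nullhomotopy of their anomaly.}
\end{quote}
This is an equivalence of spaces. It holds more generally for a class of theories we call `factorizable', for all $n \ge 2$ and any connected structure group. Here we do use the cobordism hypothesis, in the form stated in Section \ref{classifying}.

The closest earlier result is that of Freed, Scheimbauer and Teleman \cite{FST}. Building on Walker's description of Reshetikhin--Turaev theory as an anomalous theory \cite{Walker}, they start from a nondegenerate braided fusion category and construct a fully extended 3-dimensional TQFT. Its target is a graded sum of invertible modules, obtained by factoring a map to a Witt spectrum through an Eilenberg--Mac Lane spectrum. We use this device too. What we add is that it arises necessarily from the TQFT axioms, in every dimension and for every presentable target, so that it accounts for \emph{all} simple theories.

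The role of the center now becomes clear (Theorem \ref{centers}). Each simple theory determines a map $H\ZZ \to W$, and it extends to points in the ordinary, non-projective sense precisely when this map is null. Its value on the circle is then a center. Two familiar 3-dimensional facts also carry over to all dimensions: the nondegeneracy of the center of a spherical fusion category \cite{Mueger}, and the Turaev--Walker theorem that a theory tensored with its mirror image is the local theory built from its own category \cite{Turaev}.

\subsection{Applications to 4-Dimensional TQFT}

Our third goal is to compute the obstruction in the case that Baez and Neuchl had in mind. For a modular braided monoidal 2-category $A$ over $\CC$, the anomaly turns out to be a character of the oriented bordism group $\Omega_5 = \ZZ/2$. So it is just a sign, its value on the manifold $\mathrm{SU}(3)/\SO(3)$. Theorem \ref{four} says that $A$ comes from a factorizable oriented 4-dimensional TQFT if and only if this sign is $+1$. The theory is then unique up to two nonzero complex numbers.

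\section{Definitions}

We use `category' to mean $(\infty,1)$-category and `$m$-category' to mean $(\infty,m)$-category, and write $\Cat_m$ for the category of small $m$-categories. Composition is written from right to left. The left and right adjoints of $f$ are $f^L$ and $f^R$. We fix a dimension $n \ge 2$ and an uncountable regular cardinal $\kappa$, and `compact' always means $\kappa$-compact.

\subsection{Rings and Targets}

Let $\Pres$ be the symmetric monoidal category of $\kappa$-compactly generated categories and functors preserving colimits and compact objects. A \define{ring} is a commutative algebra $R$ in $\Pres$. The $R$-modules in $\Pres$ form a new ring $\Sigma R$, whose unit object is $R$ \cite{Aoki,Stefanich}. Colimits and tensor products in $\Sigma R$ agree with those taken among all presentable $R$-modules.

Any two objects $p,q$ of an $R$-module have an internal hom $\hom(p,q) \in R$. We call $p$ \define{atomic} if $\hom(p,-)$ preserves colimits and the $R$-action. We write $\gen{p}$ for the smallest full subcategory containing $p$ and closed under colimits and the $R$-action, and say that $p$ \define{generates} this subcategory. We need the following standard facts.

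\begin{enumerate}
\item[(a)] For an algebra $A$ in $R$, let $\Sigma A \in \Sigma R$ be the category of right $A$-modules, pointed by $A$. This gives a fully faithful symmetric monoidal functor from algebras to pointed $R$-modules. Its image consists of the pairs $(L,p)$ with $p$ an atomic generator, and then $A = \hom(p,p)$. On commutative algebras it is left adjoint to $T \mapsto \hom_T(1,1)$. Among all presentable $R$-modules $\Sigma A$ is dualizable, its dual being the category of left modules. The evaluation is $\otimes_A$, and the coevaluation $R \to \Bimod_A(R)$ picks out $A$. See \cite[\S\S 4.8.4--4.8.5]{HA}.

\item[(b)] Taking enriched presheaves is a symmetric monoidal functor from small $R$-enriched categories to $\Sigma R$, left adjoint to taking compact objects. The Yoneda embedding is fully faithful, and its image is a generating family of atomic objects \cite{Heine,RZ}.

\item[(c)] A map of $R$-modules is fully faithful if it sends a generating family of atomic objects to atomic objects and induces equivalences on the homs between them. (Extend by colimits and the action in one variable at a time.)

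\item[(d)] If $S$ is an $E_\infty$-space, symmetric monoidal $m$-categories over $S$ are the same as lax symmetric monoidal functors $S \to \Cat_m$. This follows from the case of spaces \cite{Ramzi}, applied levelwise to $m$-fold Segal spaces.
\end{enumerate}

Let $P_0$ be the ring of spaces and $P_{j+1} = \Sigma P_j$. By induction, the compact objects of a $P_j$-module form a $(j+1)$-category, which we denote by the same symbol.

\begin{defn}
A \define{target} is a ring $V$ equipped with a ring map $P_{n-2} \to V$.
\end{defn}

The basic example is $V = \Sigma^{n-2}\Vect$. Its objects are cocomplete linear categories when $n = 3$ and cocomplete linear 2-categories when $n = 4$. We now fix a target $V$. Every $V$-module has an underlying $(n-1)$-category and every $\Sigma V$-module has an underlying $n$-category. Iterating (b), these constructions have symmetric monoidal left adjoints
\[ \Lin \maps \Cat_{n-1} \to \Sigma V, \qquad \Lin \maps \Cat_n \to \Sigma^2 V . \]
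In both cases the objects of $D$ give atomic generators of $\Lin(D)$. In the second case their homs are $\Lin(\hom_D(s,t))$.

Here is the descent lemma mentioned in the introduction. Note that the morphisms $p \to q$ in a $\Sigma R$-module are the compact objects of the $R$-module $\hom(p,q)$, so it makes sense for them to have adjoints.

\begin{lma} \label{descent}
Let $R$ be a ring, and let $a \maps p \to q$ and $b \maps q \to p$ be morphisms in a $\Sigma R$-module. Suppose that $b$ has a left adjoint and that $1_q \in \gen{ab}$ in the $R$-module $\hom(q,q)$. Then $q \in \gen{p}$.
\end{lma}

\begin{proof}
The subcategory $\gen{p}$ is generated under colimits by a set of compact multiples of $p$, so its inclusion has a right adjoint. Let $c \maps q' \to q$ be the counit at $q$. Since $M \otimes p \in \gen{p}$ for all $M \in \Sigma R$, composition with $c$ is an equivalence $\hom(p,q') \to \hom(p,q)$. In particular $a \simeq ca'$ for some $a' \maps p \to q'$.

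Precomposition with $b$ is left adjoint to precomposition with $b^L$. So for $r \in R$ and $h \in \hom(q,q')$, composition with $c$ gives an equivalence
\begin{align*}
\Map(r \otimes a'b,\, h) &\simeq \Map(r \otimes a',\, hb^L) \\
&\simeq \Map(r \otimes a,\, chb^L) \simeq \Map(r \otimes ab,\, ch).
\end{align*}
Taking colimits in the first variable, we see that $c_* \maps \hom(q,q') \to \hom(q,q)$ is fully faithful on $I = \gen{a'b}$. Its image $c_* I$ is thus closed under colimits and the $R$-action. It contains $ab$, so there is $s \in I$ with $cs \simeq 1_q$.

Since $1_q$ is compact, $s$ is compact in $I$. As $I$ is generated under colimits by objects that are compact in $\hom(q,q')$, the object $s$ is compact there too. So it is a morphism $q \to q'$, and $q$ is a retract of $q' \in \gen{p}$.
\end{proof}

\subsection{Nondegenerate Braided Algebras}

A \define{braided algebra} is an $E_2$-algebra $A$ in $V$. For $V = \Sigma^2\Vect$ it is a linear braided monoidal 2-category. By (a), $E = \Sigma A$ is an algebra in $\Sigma V$, whose unit is the free module functor $f \maps V \to E$. We may then form the pointed $\Sigma V$-module $\Sigma^2 A = \Sigma E$.

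In the other direction, any object $X$ of a $\Sigma V$-module $L$ has a \define{center}, the braided algebra
\[ \Z(X) = \hom(1_X,1_X). \]
This is the general notion of center described in \cite{BD,BN}. For instance, if $C$ is a dualizable algebra in $V$ then $\Z(\Sigma C)$ consists of the bimodule endomorphisms of $C$, and is the usual center of $C$. We call $(L,X)$ \define{principal} if $X$ is an atomic generator of $L$ and $1_X$ is an atomic generator of $\hom(X,X)$. Applying (a) twice, $\Sigma^2$ and $\Z$ are inverse equivalences between braided algebras and principal pairs.

In an $m$-category we declare every $m$-morphism \define{fully adjointable}. For $1 \le k < m$, a $k$-morphism is fully adjointable if it lies in a doubly infinite chain of adjoints whose units and counits are all fully adjointable. An object of a symmetric monoidal $m$-category is thus fully dualizable if it has a dual with fully adjointable evaluation and coevaluation.

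Suppose $A$ is dualizable as an object of $V$, and hence compact. Then $f$ has both adjoints in $\Sigma V$: the forgetful functor $f^R$, and $f^L = - \otimes_A A^\vee$. Moreover $E$ is dualizable in $\Sigma V$, since the bimodule $A$ is a countable colimit of compact free bimodules. Thus $\hom(E,E) \simeq \Bimod_A(V)$.

\begin{defn} \label{nondeg}
A braided algebra $A$, with $E = \Sigma A$, is \define{nondegenerate} if:
\begin{enumerate}
\item[(i)] $A$ is dualizable as an object of $V$.
\item[(ii)] The unit $u \maps 1 \to A$ is fully adjointable in $V$, and the product $m \maps A \otimes A \to A$ is fully adjointable in $\Bimod_A(V)$.
\item[(iii)] The algebra map $\theta \maps E \otimes E^{\rm op} \to \hom(E,E)$ given by left and right multiplication is an equivalence.
\item[(iv)] $1 \in \gen{A}$ in $V$.
\end{enumerate}
\end{defn}

Condition (ii) is a rigidity condition, and is empty for $n = 2$. Condition (iii) is a form of factorizability. Indeed, taking endomorphisms of the unit objects, it gives
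\begin{equation} \label{factor}
A \otimes A^{\rm rev} \simeq \Z(\Sigma A),
\end{equation}
where $A^{\rm rev}$ is the reversed braided algebra, defined by $\Sigma(A^{\rm rev}) = E^{\rm op}$. Condition (iv) excludes such things as $A = 0$. The next lemma is the usual characterization of Azumaya algebras in our setting; compare \cite{BJSS}.

\begin{lma} \label{azumaya}
If $A$ satisfies {\rm (i)}, then $\Sigma^2 A$ is invertible in $\Sigma^2 V$ if and only if $A$ satisfies {\rm (iii)} and {\rm (iv)}.
\end{lma}

\begin{proof}
We first show that (iv) holds if and only if $V \in \gen{E}$, that is, if and only if $E$ generates $\Sigma V$. One direction is Lemma \ref{descent} with $a = f^R$ and $b = f$. For the other, consider those $M \in \Sigma V$ such that every $V$-linear colimit-preserving functor $M \to V$ lands in $\gen{A}$. This class is closed under colimits, since a colimit in $\Sigma V$ is generated by the images of its terms. It contains every $E \otimes N$: this is generated by objects $A \otimes z$ with $z \in N$, their images in $V$ are $A$-modules, and an $A$-module $v$ is a retract of $A \otimes v$. So if $V \in \gen{E}$ the class contains $V$, and the identity functor shows that $1 \in \gen{A}$.

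A dualizable object is invertible precisely when its coevaluation is an equivalence, and then its evaluation is one too. We apply this to the duality for $\Sigma E$ in (a); note that equivalences preserve compact objects. The evaluation sends the generator $E \otimes E$ to $E$. So if $\Sigma E$ is invertible, $E$ generates $\Sigma V$.

We may therefore assume that $E$ generates. Then so does $E^\vee$, because $E$ is a retract of $E \otimes E^\vee \otimes E$. Being dualizable, $E^\vee$ is atomic. By (a), $M \mapsto E \otimes M$ is an equivalence from $\Sigma V$ to left $\hom(E,E)$-modules. The coevaluation of $\Sigma E$ is this equivalence followed by restriction along $\theta$. By (a) again, it is an equivalence if and only if $\theta$ is.
\end{proof}

\begin{defn}
The \define{Witt spectrum} $W$ is the connective spectrum of invertible objects of $\Sigma^2 V$. Sending each such object to its underlying $n$-category is a lax symmetric monoidal functor $W \to \Cat_n$. The \define{projective target} $\PP$ is the symmetric monoidal $n$-category over $W$ corresponding to it by (d).
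\end{defn}

An object of $\PP$ is thus a pair $(L,X)$, with $L$ an invertible $\Sigma V$-module and $X \in L$ compact. The fiber over the unit of $W$ is $\Sigma V$. For projective targets of this kind see Van Dyke \cite{VD}.

\begin{lma} \label{fd}
The functor $\Sigma^2$ is an equivalence from the space of nondegenerate braided algebras to the space of principal, fully dualizable objects of $\PP$.
\end{lma}

\begin{proof}
Let $A$ be a braided algebra with $L = \Sigma^2 A$ invertible, and let $X$ be the base point. By Lemma \ref{azumaya} it suffices to show that $X$ is fully dualizable in $\PP$ if and only if (i) and (ii) hold.

The evaluation of $L$ is an equivalence, so $E$ is compact in $\Sigma V$. Thus $X$, viewed as a morphism $\Sigma V \to L$ in $\Sigma^2 V$, has the right adjoint $X^R = \hom(X,-)$ there. Tensoring with $X$ on the underlying category of $\PP$ covers an autoequivalence of $W$, and on the fiber over $L'$ it is the functor $X \otimes L'$. So it has a right adjoint, given by the functors $X^R \otimes L'$, and this right adjoint commutes with tensoring by other objects. It follows that $X$ is dualizable, that $X^\vee \otimes X \simeq E$, and that the coevaluation is $f \maps V \to E$.

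Since $W$ is a groupoid, a morphism in a fiber of $\PP$ has an adjoint in $\PP$ if and only if it has one in that fiber, and likewise for higher morphisms. The evaluation of $X$ is the transpose of $f$. Transposition takes adjunctions to adjunctions and is an equivalence on hom $(n-1)$-categories. So $X$ is fully dualizable if and only if $f$ is fully adjointable in $\Sigma V$.

If it is, then $A = f^R f$ has the dual $f^L f$, and the unit and counit of $f \dashv f^R$ are $u$ and $m$. This gives (i) and (ii). Conversely, (i) gives $f$ both adjoints, which suffices when $n = 2$ by \cite[Proposition 4.2.3]{Lurie}. When $n \ge 3$, taking right adjoints in the triangle identities shows that $m^R$ and $u^R$ are the unit and counit of an adjunction $f^R \dashv f$. So by (ii) all units and counits in the chain $\cdots \dashv f \dashv f^R \dashv f \dashv \cdots$ are fully adjointable.
\end{proof}

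\subsection{Field Theories}

Fix a connected topological group $G$ with a homomorphism to $\SO(n)$. Let $\B$ be the fully extended cobordism $n$-category of manifolds with $G$-structure \cite{CS,Lurie}. Its objects have duals, and its $k$-morphisms have both adjoints for $k < n$. Let $\Omega\B = \hom_\B(\emptyset,\emptyset)$. This is the symmetric monoidal $(n-1)$-category of closed 1-manifolds and iterated cobordisms between them.

\begin{defn}
A \define{TQFT extended to circles} is a symmetric monoidal functor $\F \maps \Omega\B \to V$. When $G = \SO(n)$ we call $\F$ \define{simple} if it sends the disc $D^n \maps \emptyset \to S^{n-1}$ to an equivalence.
\end{defn}

Let $x$ be the positive point, let $y = x^\vee \otimes x$, and let $e \maps \emptyset \to y$ be the coevaluation, which is an arc. By $S^1$ we mean the bounding circle $e^R e$. Since $G$ is connected, every object of $\B$ is equivalent to a tensor product of copies of $x$ and $x^\vee$. Counting points with signs gives a symmetric monoidal functor $\B \to \ZZ$, whose fiber over $d$ we call $\B_d$. The objects of $\B_0$ are the powers of $y$.

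Inverting all morphisms of $\B$ gives a connective spectrum $M$ with $\pi_0 M = \ZZ$. It is the Madsen--Tillmann spectrum $\Sigma^n MTG$ \cite{GMTW,SP}. (Applied to a spectrum, $\Sigma$ means suspension.) There is a cofiber sequence $\tau_{\ge 1} M \to M \to H\ZZ$.

\begin{defn}
A \define{projective TQFT} is a symmetric monoidal functor $\B \to \PP$. It is \define{principal} if its value on $x$ is. The composite $\B \to \PP \to W$ factors uniquely through $M$, and we call its restriction $\tau_{\ge 1} M \to W$ the \define{anomaly}. A \define{trivialization} is a nullhomotopy of the anomaly, or equivalently a factorization of $M \to W$ through a map $\lambda \maps H\ZZ \to W$.
\end{defn}

We can unpack this as follows. A \define{graded ring} is a lax symmetric monoidal functor $\T \maps \ZZ \to \Sigma^2 V$, that is, a commutative algebra in $\ZZ$-graded $\Sigma V$-modules. It is \define{strong} if the maps $\Sigma V \to \T_0$ and $\T_a \otimes \T_b \to \T_{a+b}$ are equivalences. Since $\ZZ$ is a group, strong graded rings are the same as maps $\lambda \maps H\ZZ \to W$, and every morphism between two of them is an equivalence.

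By (d) there is a graded ring $\U$ with $\U_d = \Lin(\B_d)$, and maps from $\U$ to the strong graded ring $\lambda$ are symmetric monoidal functors $\B \to \ZZ \times_W \PP$ over $\ZZ$. Therefore \emph{the space of projective TQFTs with trivialization is the full subcategory of strong objects among graded rings under $\U$.} Since $\hom(1,1) = V$ in a strong graded ring, such a theory \define{restricts} to a TQFT extended to circles.

\section{The Extension to Points}

We now construct an inverse to restriction. We first associate a graded ring $\T^\F$ to any TQFT $\F$ extended to circles. We then isolate a condition on $\T^\F$, and verify it for simple theories. Finally we show that this condition makes $\T^\F$ strong.

\subsection{$\T^\F$ as a Graded Ring}

Let $O = \hom_\U(1,1) = \Lin(\Omega\B)$, a commutative algebra in $\Sigma V$. A TQFT extended to circles is the same as a map of commutative algebras $\F \maps O \to V$. Regarding $\Sigma O$ and $\Sigma V$ as graded rings concentrated in degree 0, we form the pushout
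\[ \T^\F = \U \otimes_{\Sigma O} \Sigma V . \]
We use the same names for manifolds and their images in $\T^\F$.

\begin{lma} \label{basechange}
The objects of $\B_d$ are atomic generators of $\T^\F_d$. For two such objects $s,t$, the $V$-module $\hom(s,t)$ is generated by the cobordisms from $s$ to $t$. We have $\hom(1,1) \simeq V$, and the resulting functor $\Omega\B \to V$ is $\F$.
\end{lma}

\begin{proof}
An object $s \in \B_d$ gives a $\Sigma O$-linear functor $\Sigma O \to \U_d$, whose right adjoint is $\hom(s,-)$ with its $O$-module structure. Since $s$ is atomic over $\Sigma V$, this right adjoint preserves colimits and is $\Sigma V$-linear. It is then $\Sigma O$-linear, because free modules generate $\Sigma O$ under colimits. So the adjunction survives base change along $\Sigma O \to \Sigma V$. Thus $s$ is atomic in $\T^\F_d$ and
\[ \hom_{\T^\F}(s,t) \simeq \Lin(\hom_\B(s,t)) \otimes_O V . \]
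Base change preserves generating families, and for $s = t = \emptyset$ the right side is $O \otimes_O V = V$.
\end{proof}

Let $\T$ be any graded ring for which the unit $V \to \hom_\T(1,1)$ is an equivalence. By (a) and the universal property of a pushout,
\begin{equation} \label{universal}
\Map(\T^\F,\T) \simeq \Map(\U,\T) \times_{\Map(O,V)} \{\F\} .
\end{equation}
With Lemma \ref{basechange}, this shows that $\F \mapsto \T^\F$ \emph{embeds the space of TQFTs extended to circles as a full subcategory of graded rings under $\U$.}

For any cobordism $g \maps \emptyset \to t$, the functor $V \to \hom(1,t)$ given by composition with $g$ has as right adjoint composition with $g^R$. So $g$ is atomic, and
\begin{equation} \label{homs}
\hom(g,h) \simeq g^R h \in V \qquad \text{for all } h \in \hom(1,t).
\end{equation}
Under the equivalence $\hom(x,x) \simeq \hom(1,y)$, the identity $1_x$ corresponds to $e$. Hence
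\[ \Z(x) = \hom(1_x,1_x) \simeq e^R e = \F(S^1). \]
This is how we make $\F(S^1)$ a braided algebra. Its unit and product are those of the monad $e^R e$, namely the disc and the pair of pants.

\subsection{Factorizability}

\begin{defn} \label{factorizable}
A TQFT $\F$ extended to circles is \define{factorizable} if in $\T^\F$ we have
\[ 1_y \in \gen{e e^R} \subseteq \hom(y,y), \qquad 1 \in \gen{e^R e} \subseteq V . \]
\end{defn}

The second condition says that $\F(S^1)$ generates $V$. The first says that two parallel strands can be built by colimits from a cup and a cap. We now show that both are automatic for simple theories.

\begin{thm} \label{simple}
Let $n \ge 3$ and $G = \SO(n)$. Then every simple TQFT extended to circles is factorizable.
\end{thm}

\begin{proof}
Recall that the right adjoint of an oriented cobordism $N$ of dimension less than $n$ is its mirror image, and that the unit and counit are $N \times [0,1]$ with corners suitably arranged.

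Let $a_1 \maps p_0 \to q_0$ be either $e$ or $e^R$. For $k \ge 1$ let $q_k$ be the identity of $q_{k-1}$. For $1 \le k \le n-1$ put $p_k = a_k a_k^R$, and let $a_{k+1} \maps p_k \to q_k$ be the counit. As a manifold, each $a_k$ is a $k$-disc. For both choices of $a_1$ we must prove $q_1 \in \gen{p_1}$.

We claim that $a_n$ has a right inverse in $\T^\F$. If $a_1 = e^R$ then $a_n$ is the disc $S^{n-1} \to \emptyset$. This is the transpose of $D^n \maps \emptyset \to S^{n-1}$, so $\F$ makes it invertible.

If $a_1 = e$ then $q_k = S^0 \times [0,1]^k$. So $q_{n-1}$ consists of two disjoint discs in the boundary of the disc $a_n$, and we may identify $a_n$ with $D^{n-1} \times [0,1]$ in such a way that its source is $p_{n-1} = S^{n-2} \times [0,1]$. Let $\overline{a}_n \maps q_{n-1} \to p_{n-1}$ be its mirror image. Then $a_n \overline{a}_n$ is diffeomorphic to $S^{n-1} \times [0,1]$, and has the same boundary as $q_n$. Removing an open ball from each of the two cubes of $q_n$ leaves a collar of this boundary, which we view as an $n$-morphism
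\[ \pi \maps q_{n-1} \sqcup S^{n-1} \sqcup S^{n-1} \to q_{n-1} . \]
We then have
\[ q_n \simeq \pi \circ (q_n \sqcup D^n \sqcup D^n), \qquad a_n \overline{a}_n \simeq \pi \circ (q_n \sqcup C), \]
where $C \maps \emptyset \to S^{n-1} \sqcup S^{n-1}$ is a cylinder. Since $\F(D^n)$ is invertible, the first formula shows that $\pi$ is invertible in $\T^\F$. The cylinder $C$ is a coevaluation for $S^{n-1}$, and $\F(S^{n-1}) \simeq 1$, so $\F(C)$ is invertible. By the second formula $a_n \overline{a}_n$ is invertible, which proves the claim.

Now let $K_1 = \hom(q_0,q_0)$, regarded as a $P_{n-2}$-module, and for $1 \le k \le n-2$ let $K_{k+1} = \hom_{K_k}(q_k,q_k)$. Then $K_k$ is a $P_{n-1-k}$-module in which $p_k, q_k$ are objects and $a_{k+1}$ is a morphism. By the claim $q_{n-1}$ is a retract of $p_{n-1}$, so $q_{n-1} \in \gen{p_{n-1}}$ in $K_{n-1}$. For $k \le n-2$, apply Lemma \ref{descent} in $K_k$ with $R = P_{n-2-k}$, $a = a_{k+1}$ and $b = a_{k+1}^R$. It shows that $q_{k+1} \in \gen{p_{k+1}}$ implies $q_k \in \gen{p_k}$. We conclude that $q_1 \in \gen{p_1}$ over $P_{n-2}$, and hence also over $V$.
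\end{proof}

\subsection{The Value on a Point}

We return to general $G$ and $n \ge 2$.

\begin{lma} \label{strong}
If $\F$ is factorizable, then $\T^\F$ is strong and the pair $(\T^\F_1,x)$ is principal.
\end{lma}

\begin{proof}
Write $\T = \T^\F$. Applying Lemma \ref{descent} with $R = V$ to the two conditions of Definition \ref{factorizable}, we obtain
\[ y \in \gen{1}, \qquad 1 \in \gen{y} \]
in $\T_0$. By Lemma \ref{basechange} and (c), the monoidal functor $\Sigma V \to \T_0$ is fully faithful, with image $\gen{1}$. This image contains $y$ and hence all its powers, which generate $\T_0$. So $\T_0 \simeq \Sigma V$.

For 0-manifolds $s,s'$ of the same degree we now have $\hom(s,s') \simeq s^\vee \otimes s'$ in $\Sigma V$. It follows that the maps
\[ \hom(s,s') \otimes \hom(t,t') \to \hom(s \otimes t, s' \otimes t') \]
are equivalences. By (c), the product $\T_a \otimes \T_b \to \T_{a+b}$ is fully faithful. To see that it is essentially surjective, take $w \in \T_{a+b}$. Since $1 \in \gen{y}$ we have $w \in \gen{w \otimes y^{|a|}}$. Writing $x^{-1}$ for $x^\vee$, the object
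\[ w \otimes y^{|a|} \simeq x^a \otimes (x^{-a} \otimes w) \]
lies in the image, and therefore so does $w$. Thus $\T$ is strong.

The case $a = 1$, $b = 0$ of this argument shows that the atomic object $x$ generates $\T_1$. It remains to show that the atomic object $e$ generates $\hom(1,y)$. But for any $g \in \hom(1,y)$ we have $g = 1_y g \in \gen{e e^R g}$, and $e e^R g \in \gen{e}$ because $e^R g$ lies in $V$.
\end{proof}

\begin{lma} \label{converse}
Let $\U \to \T$ be a principal projective TQFT with trivialization, and let $\F$ be its restriction. Then $\F$ is factorizable, and the map $\phi \maps \T^\F \to \T$ given by \eqref{universal} is an equivalence.
\end{lma}

\begin{proof}
The map $\phi$ is the identity on $\hom(1,1) = V$ and preserves adjunctions. By \eqref{homs}, which holds in $\T$ as well, it induces an equivalence on $\hom(g,h)$ whenever $g \maps \emptyset \to t$ is a cobordism and $h \in \hom(1,t)$ is arbitrary. Such $g$ generate, so $\phi$ is fully faithful on $\hom(1,t)$. Taking $t = y^\vee \otimes y$, it is fully faithful on $\hom(y,y)$. As it also preserves colimits and the $V$-action, we may check Definition \ref{factorizable} in $\T$.

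The value of the theory on $x$ is principal and fully dualizable. By Lemma \ref{fd} it is $\Sigma^2 A$ for a nondegenerate $A$. In $\T_0 = \Sigma V$ the object $y$ becomes $\hom(x,x) = \Sigma A$, and $e$ becomes the free module functor. Thus $e^R e$ becomes $A$, which generates $V$ by condition (iv). Moreover $\hom(y,y)$ becomes $\Bimod_A(V)$, and $e e^R$ becomes the free bimodule $A \otimes A$, which generates. So $\F$ is factorizable.

By Lemma \ref{strong}, $\phi$ is now a morphism between strong graded rings, and hence an equivalence.
\end{proof}

These two lemmas say that two full subcategories of graded rings under $\U$ coincide. Together with Lemma \ref{fd} and the formula $\Z(x) \simeq \F(S^1)$, they prove:

\begin{thm} \label{extension}
Restriction is an equivalence from the space of principal projective TQFTs with trivialization to the space of factorizable TQFTs extended to circles. If $\F$ is factorizable, the braided algebra $A = \F(S^1)$ is nondegenerate, and the projective TQFT extending $\F$ sends the point to $\Sigma^2 A$ with its base point.
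\end{thm}

\section{Classifying TQFTs by the Circle}
\label{classifying}

\subsection{Modular Algebras}

We now invoke the cobordism hypothesis in the following form \cite[Theorem 2.4.26]{Lurie}. For any symmetric monoidal $n$-category $\mathcal C$, the group $\mathrm{O}(n)$ acts on the space of fully dualizable objects of $\mathcal C$, and evaluation at $x$ identifies the space of symmetric monoidal functors $\B \to \mathcal C$ with the space of homotopy $G$-fixed points. Lurie gives a detailed sketch of the proof; see also Grady and Pavlov \cite{GP}. We take this result as given. It enters only in Theorem \ref{classification}, part (3) of Theorem \ref{centers}, and Theorem \ref{four}.

By Lemma \ref{fd}, the nondegenerate braided algebras form a union of components of the space of fully dualizable objects of $\PP$. Since $G$ is connected, it acts on them.

\begin{defn}
A \define{modular algebra} is a homotopy $G$-fixed point in the space of nondegenerate braided algebras. Its \define{anomaly} is that of the corresponding projective TQFT.
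\end{defn}

Given a nondegenerate $A$, let $u_2 \maps 1 \to A$ be its unit, and for $2 \le k < n$ let $u_{k+1}$ be the unit of the adjunction $u_k \dashv u_k^R$. We call $A$ \define{simple} if $u_n$ is invertible. For a linear braided monoidal category this says that the unit object has only scalar endomorphisms. For a linear braided monoidal 2-category it says the same of the identity 1-morphism of the unit object.

\begin{thm} \label{classification}
For any $n \ge 2$, any connected $G$ and any target $V$, sending $\F$ to $\F(S^1)$ gives an equivalence between:
\begin{enumerate}
\item the space of factorizable $n$-dimensional TQFTs extended to circles;
\item the space of modular algebras in $V$ equipped with a nullhomotopy of their anomaly $\tau_{\ge 1}\Sigma^n MTG \to W$.
\end{enumerate}
For $n \ge 3$ and $G = \SO(n)$ it restricts to an equivalence between the space of all simple TQFTs extended to circles and the space of simple modular algebras with such a nullhomotopy.
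\end{thm}

\begin{proof}
By the cobordism hypothesis and Lemma \ref{fd}, modular algebras are the same as principal projective TQFTs. The first statement then follows from Theorem \ref{extension}. Simple theories are factorizable by Theorem \ref{simple}. Finally, if $A = \F(S^1)$ then $u_2 = \F(D^2)$, and inductively $u_k = \F(D^k)$. So $A$ is simple if and only if $\F$ is.
\end{proof}

\subsection{Centers}

By a \define{fully extended TQFT} we mean a symmetric monoidal functor $\B \to \Sigma V$. The \define{Witt class} of a nondegenerate $A$ is the class of $\Sigma^2 A$ in $\pi_0 W$. For a factorizable theory $\F$, let $\lambda_\F \maps H\ZZ \to W$ be the map given by the strong graded ring $\T^\F$. It sends $1$ to the Witt class of $\F(S^1)$.

\begin{thm} \label{centers}
Let $\F$ be a factorizable TQFT extended to circles, and let $A = \F(S^1)$.
\begin{enumerate}
\item The space of fully extended TQFTs restricting to $\F$ is equivalent to the space of nullhomotopies of $\lambda_\F$. If one of them sends the point to $Y$, then $A \simeq \Z(Y)$.
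\item If $G = \SO(n)$, the theory $N \mapsto \F(N) \otimes \F(\overline N)$ is the restriction of a fully extended TQFT. This sends the point to $\Sigma A$, whose center is $A \otimes A^{\rm rev}$.
\item A nondegenerate braided algebra has trivial Witt class if and only if it is the center of the value on a point of a fully extended framed TQFT with factorizable restriction.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Let $\T$ be the constant graded ring with value $\Sigma V$, which corresponds to $\lambda = 0$. Fully extended TQFTs are maps $\U \to \T$. By \eqref{universal}, those restricting to $\F$ are maps $\T^\F \to \T$. Both graded rings are strong, so these maps are the paths from $\lambda_\F$ to $0$. Each gives an equivalence $(\T^\F_1,x) \simeq (\Sigma V,Y)$, and hence $A \simeq \Z(Y)$.

(2) The symmetric monoidal functor $N \mapsto N \sqcup \overline N$ takes $\B$ into $\B_0$. Compose it with $\B_0 \to \T^\F_0 \simeq \Sigma V$. The point goes to $y \simeq \hom(x,x) \simeq \Sigma A$, whose center is given by \eqref{factor}.

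(3) One direction follows from (1). Conversely, suppose that $A'$ is nondegenerate and $\Sigma^2 A' \simeq \Sigma V$, and let $Y$ be the image of the base point. Then $(\Sigma V,Y)$ is principal with $\Z(Y) \simeq A'$. By Lemma \ref{fd}, $Y$ is fully dualizable in $\PP$, and so in the fiber $\Sigma V$. The cobordism hypothesis gives a fully extended framed TQFT with value $Y$, and Lemma \ref{converse} shows that its restriction is factorizable.
\end{proof}

In particular, if $Y$ is the value on a point of a simple fully extended oriented TQFT of dimension $n \ge 3$, then $\Z(Y)$ is nondegenerate.

\subsection{Braided Monoidal 2-Categories}

We finally specialize to $n = 4$, $G = \SO(4)$ and $V = \Sigma^2\Vect$, where $\Vect$ is the category of complex vector spaces. We call a modular algebra in this setting a \define{modular braided monoidal 2-category}.

\begin{thm} \label{four}
The anomaly of a modular braided monoidal 2-category $A$ is determined up to homotopy by a sign $\epsilon(A)$, its value on the 5-manifold $\mathrm{SU}(3)/\SO(3)$. There is a factorizable oriented 4-dimensional TQFT $\F$, extended to circles, with an equivalence of modular algebras $\F(S^1) \simeq A$ if and only if $\epsilon(A) = 1$. The isomorphism classes of such data then form a torsor over $(\CC^\times)^2$. These theories are simple if $A$ is, and every simple theory arises in this way.
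\end{thm}

\begin{proof}
By Theorem \ref{classification} we need only compute the space $\Map(N,W)$, where $N = \tau_{\ge 1} M_4$ and $M_d = \Sigma^d MT\SO(d)$. We use the following facts \cite{Ebert,GMTW,KKNO}. For $j < d$, $\pi_j M_d$ is the oriented bordism group $\Omega_j$. We have $\pi_4 M_4 \cong \ZZ^2$, detected by Euler characteristic and signature. We have $\pi_5 M_5 \cong \Omega_5 \oplus \ZZ/2$, the second coordinate being the semicharacteristic $b_0 + b_2 + b_4$ modulo 2. The group $\Omega_5 \cong \ZZ/2$ is generated by $\mathrm{SU}(3)/\SO(3)$. Lastly, there is a cofiber sequence
\[ M_4 \to M_5 \to Q = \Sigma^{5}\Sigma^\infty B\SO(5)_+ . \]

Since $\Omega_1 = \Omega_2 = \Omega_3 = 0$, the spectrum $N$ is 3-connected, so only $\tau_{\ge 4} W$ matters. For any ring $R$, the automorphisms of the unit of $\Sigma R$ are the invertible objects of $R$. Thus the fourfold loop space of $W$ is the groupoid of complex lines, and $\tau_{\ge 4} W \simeq \Sigma^5 H\CC^\times$. As $\CC^\times$ is divisible,
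\[ \pi_i \Map(N,W) \cong \mathrm{Hom}(H_{5-i}N,\CC^\times). \]
This is $(\CC^\times)^2$ for $i = 1$ and zero for $i \ge 2$. For $i = 0$ we use Whitehead's exact sequence, which gives $H_5 N \cong \pi_5 M_4 / \eta\, \pi_4 M_4$, where $\eta$ is the Hopf map.

We have $\pi_5 Q = \ZZ$ and $\pi_6 Q = \eta\,\pi_5 Q$, since $B\SO(5)$ is simply connected. As $\pi_5 M_5$ is finite, the long exact sequence shows that $\pi_5 M_4 \to \pi_5 M_5$ is onto, with kernel contained in $\eta\,\pi_4 M_4$. The image of $\eta\,\pi_4 M_4$ is generated by the classes of $X \times S^1$ for closed 4-manifolds $X$. These all bound, and $\CC P^2 \times S^1$ has odd semicharacteristic. So this image is exactly the kernel of $\pi_5 M_5 \to \Omega_5$, and $H_5 N \cong \Omega_5$.

The anomaly is therefore classified by a character of $\Omega_5$. When it is trivial, its nullhomotopies form a torsor over $(\CC^\times)^2$.
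\end{proof}

\section{Conclusions}

We have seen that for a simple TQFT, stopping at circles loses no information: the point can always be restored, at the price of working projectively. Several questions remain.

1) Nondegeneracy is given by the explicit conditions of Definition \ref{nondeg}, but the fixed point structure on a modular algebra is defined abstractly. For $n = 4$ it would be useful to unpack it into a finite list of morphisms and laws, as \cite{BN} does for the braiding, and to find a formula for $\epsilon(A)$ analogous to the Gauss sum of a modular tensor category. We have also not decided whether $\epsilon(A) = 1$ forces $A$ to be a center.

2) Baez and Neuchl proposed to reach 4-dimensional TQFTs through a presentation of the braided monoidal 2-category $\hom(\emptyset,S^1)$. Our argument avoids such a presentation and does not supply one.

3) We have not classified theories that fail to be factorizable. For $V = \Sigma^{n-2}\Vect$ with $n \ge 3$ one expects every oriented theory to be a direct sum of simple ones, as in \cite{BDSV}. For derived targets there is no reason to expect this, and it would be interesting to know which of the non-simple theories found there are factorizable.

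4) A theory extended only down to closed $k$-manifolds assigns an $E_{k+1}$-algebra to the $k$-sphere. We expect an analog of Theorem \ref{classification}, with $\tau_{\ge k} M$ in place of $\tau_{\ge 1} M$, for theories with no nontrivial operators of dimension less than $k$. This would give a field-theoretic meaning to the nondegenerate objects in each of the remaining rows of the Baez--Dolan periodic table.

\end{document}
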